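# The weak-friction limit of Hamiltonian systems with many degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Hamiltonian system with one degree of freedom, weakly coupled to a heat bath, averages to a diffusion on the graph of connected components of its energy levels. With $d\ge2$ degrees of freedom, this was known when the flow is ergodic on those components, or after adding a strong energy-conserving noise. We prove that the graph limit holds with no added noise for $C^2$-generic Hamiltonians, and for $C^{1,\alpha}$-generic potentials with $\alpha<1/2$, in every dimension. In contrast, it is false for every nonconstant smooth potential on $\mathbb T^2$. We also determine the low-friction exponent of the mobility in a periodic potential. For every smooth potential the mobility is $\gamma^{-1+o(1)}$, and for $d=2$ it is asymptotic to a positive multiple of $\gamma^{-1}$.

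## 1. Introduction

Consider Langevin dynamics $X^\gamma_t=(q_t,p_t)$ with friction $\gamma$ and unit temperature, on the time scale $1/\gamma$:
$$
dq=\gamma^{-1}\nabla_pH\,dt,\qquad dp=-\gamma^{-1}\nabla_qH\,dt-\nabla_pH\,dt+\sqrt2\,dB. \tag{1}
$$
We ask which variables survive as $\gamma\to0$, and how they evolve.

### 1.1 Previous results

**Averaging.** For $d=1$ the limit is a diffusion on the Reeb graph of $H$. This is due to Freidlin and Wentzell [FW], and to Freidlin and Weber [FWb1] for degenerate noise. Duong, Lamacz, Peletier and Sharma [DLPS] gave a variational proof, whose central step is local equilibrium on level sets.

For $d\ge2$ these arguments need ergodicity on level sets, which fails for $C^\infty$-generic Hamiltonians [MM]. To my knowledge, ergodicity of $C^2$-generic Hamiltonians is open. The graph limits in [FWb2], [DLPS, §4] and [Fr] therefore add a much stronger, energy-conserving noise that enforces ergodicity.

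For elliptic diffusions with a large incompressible drift, it is well known that Sobolev first integrals govern the limit [BGW, BHN, CKRZ]. See [BvR, BR] for Dirichlet-form approaches, and [L] for a non-ergodic flow without such integrals. These results do not determine the first integrals of a typical Hamiltonian flow.

**Mobility.** Let $H=|p|^2/2+V(q)$ with $V$ periodic. Let $D_e^\gamma$ be the effective diffusion coefficient, or mobility, in the unit direction $e$ and in the original time scale. For $d=1$, Hairer and Pavliotis [HP] proved that $\gamma D^\gamma_e$ has a positive limit.

For non-separable potentials with $d=2$, simulations suggested $D^\gamma_e\sim\gamma^{-\sigma}$ with $\sigma=1/2$ [CBY], with $\sigma\le1/3$ [BF], or with $\sigma$ depending on $V$ [PSV]. Pavliotis, Stoltz and Vaes [PSV] report that no theoretical results exist in this case and that a universal scaling is not expected.

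### 1.2 Setting

Throughout, $d\geq2$, $M=Q\times\mathbb R^d$ and $H_0=|p|^2/2+V_0(q)$. Either $Q=\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and $V_0=0$, or $Q=\mathbb R^d$ and $V_0\ge0$ is smooth and proper, with bounded Hessian and $e^{-V_0}\in L^1$. We use two Baire spaces of Hamiltonians.

- $\mathcal T$ consists of the $H$ with $\nabla_p^2H>0$ such that $H-H_0$ lies in the $C^2$-closure of $C_c^\infty(M)$. It carries the $C^2$ distance.
- $\mathcal P_\alpha$, for $0\le\alpha<1$, consists of the $H=H_0+W(q)$ with $W$ in the $C^{1,\alpha}$-closure of $C_c^\infty(Q)$. It carries the $C^{1,\alpha}$ distance, where $C^{1,0}=C^1$.

Equation (1) is weakly well posed, by Girsanov's theorem in the second case. It preserves $\mu=Z^{-1}e^{-H}dq\,dp$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\mu)$. Put $X_a=(\nabla_pa,-\nabla_qa)$, $\{a,b\}=db(X_a)$ and $A=\{H,\cdot\}$. The generator of (1) is
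$$L_\gamma=\gamma^{-1}A+S,\qquad S=\Delta_p-\nabla_pH\cdot\nabla_p .$$
Define
$$
\mathcal V=\{f\in L^2(\mu):\nabla_pf\in L^2(\mu)\},\qquad \mathcal E(f,g)=\int\nabla_pf\cdot\nabla_pg\,d\mu,\qquad \mathcal E(f)=\mathcal E(f,f).
$$
The space of **finite-energy first integrals** is
$$\mathcal K=\mathcal K(H)=\Big\{f\in\mathcal V:\ \int fA\varphi\,dq\,dp=0\ \text{ for all }\varphi\in C_c^1(M)\Big\}.$$

Let $V_H(q)=\min_pH(q,p)$. The components of a regular level $\{H=E\}$ correspond to the components of $\{V_H<E\}$. The space $\mathcal K_\Gamma$ of **graph functions** consists of those $f\in\mathcal V$ of the form $F(q,H(q,p))$, where for a.e. $E$ the function $F(\cdot,E)$ is constant on each component of $\{V_H<E\}$. Lemma 3.1 shows that $\mathcal K_\Gamma\subset\mathcal K$.

The **graph diffusion** is the process with Dirichlet form $(\mathcal E,\mathcal K_\Gamma)$. For a Morse function $H$ it is the Freidlin–Wentzell process on the Reeb graph. On an edge its generator is $F\mapsto m^{-1}e^{E}(ae^{-E}F')'$, where $m$ and $a$ are the integrals of $1$ and $|\nabla_pH|^2$ against $\delta(H-E)$ over the component. At vertices it has the gluing condition $\sum\pm aF'=0$.

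### 1.3 Results

The first theorem identifies the limit for every $H$. It adapts the elliptic theory cited above to degenerate noise, and serves as the framework for the main results.

**Theorem 1.** *Let $H\in\mathcal T\cup\mathcal P_0$. The closure of $\mathcal K$ in $L^2(\mu)$ is $L^2(\mathcal G,\mu)$ for a $\sigma$-algebra $\mathcal G$, and $(\mathcal E,\mathcal K)$ is a Dirichlet form on this space. Let $P_t$ be its semigroup. As $\gamma\to0$, the following hold.*

*(a) For $g\in L^2(\mu)$ and $\lambda>0$, $(\lambda-L_\gamma)^{-1}g$ converges in $\mathcal V$ to the unique $R_\lambda g\in\mathcal K$ such that*
$$\lambda\langle R_\lambda g,f\rangle+\mathcal E(R_\lambda g,f)=\langle g,f\rangle\qquad\text{for all } f\in\mathcal K.$$

*(b) For an initial law $\rho\ll\mu$, bounded $\mathcal G$-measurable $g_i$, and $0\le t_1\le\dots\le t_m$,*
$$\mathbb E\prod_i g_i(X^\gamma_{t_i})\to\int P_{t_1}\big(g_1P_{t_2-t_1}(g_2\cdots)\big)\,d\rho .$$
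*For the stationary process and every $g\in L^2(\mu)$, $\int_0^t(g-\mathbb E_\mu[g|\mathcal G])(X_s^\gamma)\,ds\to0$ in mean square.*

*(c) If $Q=\mathbb T^d$ and $H\in\mathcal P_0$, then*
$$\gamma D^\gamma_e\to D^0_e:=\sup_{f\in\mathcal K}\big(2\langle e\cdot p,f\rangle-\mathcal E(f)\big),\qquad\text{and}\qquad D_e^0\le\gamma D_e^\gamma\le1 .$$

By the entropy inequality, the averaging in (b) also holds in probability under any path laws whose relative entropy with respect to the stationary law stays bounded. This is the analogue of the approximate solutions of [DLPS].

The main results are the next two theorems.

**Theorem 2 (the graph limit is generic).** *For every $d\ge2$, the equality $\mathcal K=\mathcal K_\Gamma$ holds*

*(a) for a residual set of $H\in\mathcal T$;*

*(b) for a residual set of $H\in\mathcal P_\alpha$, for each $0\le\alpha<1/2$.*

*For these $H$, the limit in Theorem 1 is the graph diffusion. In case (b) with $Q=\mathbb T^d$, we have $\gamma D^\gamma_e\to0$.*

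**Theorem 3 (smooth periodic potentials).** *Let $H=|p|^2/2+V(q)$ with $V\in C^\infty(\mathbb T^d)$, and let $|e|=1$.*

*(a) For every $\epsilon>0$ and all sufficiently small $\gamma$, we have $\gamma^{-1+\epsilon}\le D_e^\gamma\le\gamma^{-1}$.*

*(b) If $d=2$, then $\gamma D_e^\gamma\to D_e^0>0$.*

*(c) If $d=2$ and $V$ is not constant, the limit of the stationary energy process $H(X_t^\gamma)$ is not the energy of the graph diffusion. Their two-time distributions differ.*

So the exponent $\sigma$ equals $1$ for all smooth potentials. The lower bounds come from high energies and their constants may be very small, which is compatible with other apparent exponents at moderate $\gamma$. Part (c) shows that adding an energy-conserving noise can change the limit.

## 2. Proof of Theorem 1

The following lemma uses the approximation method of Degond [De]; see also [DLPS, Appendix C].

**Lemma 2.1.** *$C_c^\infty(M)$ is a core for $L_\gamma$ in $L^2(\mu)$. Every $u\in D(L_\gamma)$ lies in $\mathcal V$, and*
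$$
-\langle L_\gamma u,u\rangle=\mathcal E(u),\qquad -\langle L_\gamma u,\varphi\rangle=\mathcal E(u,\varphi)+\gamma^{-1}\langle u,A\varphi\rangle \tag{2}
$$
*for all $\varphi\in\mathcal V$ with $A\varphi\in L^2(\mu)$.*

*Proof.* For $u\in C_c^\infty$, (2) is integration by parts. The first identity shows that the graph norm controls the norm of $\mathcal V$, so (2) extends to the graph closure of $C_c^\infty$. It remains to solve $(1-L_\gamma)u=g$ in this closure, for any $g\in L^2(\mu)$.

The form $\langle u,\varphi\rangle+\mathcal E(u,\varphi)+\gamma^{-1}\langle u,A\varphi\rangle$ on $\mathcal V\times C_c^\infty$ is coercive. Lions' version of the Lax–Milgram lemma gives a distributional solution $u\in\mathcal V$.

Let $\chi_R=\chi(H/R)$, where $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. Then $A\chi_R=0$. Also $\nabla_p\chi_R$ and $S\chi_R$ are uniformly bounded and tend to $0$ pointwise. Hence $\chi_Ru\to u$ and $L_\gamma(\chi_Ru)\to L_\gamma u$ in $L^2(\mu)$, and we may assume that $u$ has compact support.

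Let $u_\delta$ be the mollification of $u$ in $q$ only. Then
$$Au_\delta-(Au)_\delta\to0,\qquad Su_\delta-(Su)_\delta\to0\qquad\text{in }L^2. \tag{3}$$
For the term $\nabla_pH\cdot\nabla_q$ this is Friedrichs' commutator lemma, since $\nabla_pH\in C^1$. For the first-order terms in $p$ it follows from $\nabla_pu\in L^2$, and $\Delta_p$ commutes with mollification.

Thus $L_\gamma u_\delta\to L_\gamma u$ in $L^2$. All $q$-derivatives of $u_\delta$ lie in $L^2$, so $\Delta_pu_\delta\in L^2$ and $u_\delta\in W^{2,2}$. Finally, approximate $u_\delta$ in $W^{2,2}$ by test functions. ∎

**The Dirichlet form.** Let $f\in\mathcal K$, and let $\theta\in C^1(\mathbb R)$ have bounded derivative. By the local version of (3), $A\theta(f_\delta)=\theta'(f_\delta)Af_\delta\to0$ in $L^2_{\rm loc}$. So $\theta(f)\in\mathcal K$. Since $\mathcal K$ is weakly closed in $\mathcal V$, the same holds for Lipschitz $\theta$. The form is therefore closed and Markovian. The $L^2$-closure of $\mathcal K$ is a closed vector lattice containing the constants, so it has the form $L^2(\mathcal G,\mu)$.

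**Part (a).** Let $u_\gamma=(\lambda-L_\gamma)^{-1}g$. By (2),
$$\lambda\|u_\gamma\|^2+\mathcal E(u_\gamma)=\langle g,u_\gamma\rangle,$$
so $u_\gamma$ is bounded in $\mathcal V$. Taking $\varphi\in C_c^1$ in (2) gives $\langle u_\gamma,A\varphi\rangle=O(\gamma)$, so every weak limit lies in $\mathcal K$. Taking $\varphi\in\mathcal K$ identifies the limit as $u=R_\lambda g$. Since $\langle g,u_\gamma\rangle\to\langle g,u\rangle=\lambda\|u\|^2+\mathcal E(u)$, the convergence is strong.

**Part (b).** By (a) and the Trotter–Kurtz theorem [EK, Theorem 1.6.1], $e^{tL_\gamma}g\to P_tg$ in $L^2(\mu)$ for $g\in L^2(\mathcal G,\mu)$. The first claim follows by the Markov property and induction.

If $g\perp L^2(\mathcal G,\mu)$, then $u_\gamma=(1-L_\gamma)^{-1}g\to0$ in $\mathcal V$. Dynkin's formula gives
$$\int_0^tg(X^\gamma_s)\,ds=\int_0^tu_\gamma(X^\gamma_s)\,ds-u_\gamma(X^\gamma_t)+u_\gamma(X^\gamma_0)+N_t,$$
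where $N$ is a martingale with $\mathbb EN_t^2=2t\,\mathcal E(u_\gamma)$. Every term on the right tends to $0$ in mean square.

**Part (c).** We first prove, by a standard hypocoercivity argument (cf. [DMS]), that
$$\|u\|\le C\|L_\gamma u\|\qquad\text{for mean-zero }u\in D(L_\gamma), \tag{4}$$
with $C$ uniform for bounded $\gamma$.

Let $\bar u(q)$ be the Gaussian average of $u$ in $p$. The Gaussian Poincaré inequality gives $\|u-\bar u\|^2\le\mathcal E(u)$. Solve $\Delta w=e^{-V}\bar u$ on $\mathbb T^d$, and put $\varphi=e^{V}p\cdot\nabla w$. Then $\|\varphi\|_{\mathcal V}+\|A\varphi\|\le C\|\bar u\|$, and the Gaussian average of $A\varphi$ is $\bar u$. By (2),
$$\|\bar u\|^2=\langle u,A\varphi\rangle-\langle u-\bar u,A\varphi\rangle\le C\big(\mathcal E(u)^{1/2}+\|L_\gamma u\|\big)\|\bar u\| .$$
Together with $\mathcal E(u)\le\|u\|\|L_\gamma u\|$, this proves (4).

By (4), $(\lambda-L_\gamma)^{-1}(e\cdot p)$ converges as $\lambda\to0$ to the mean-zero solution $\phi_\gamma$ of $-L_\gamma\phi_\gamma=e\cdot p$, and $\|\phi_\gamma\|\le C$. The standard formula for the diffusion coefficient [HP, PSV] reads
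$$\gamma D_e^\gamma=\langle e\cdot p,\phi_\gamma\rangle=\mathcal E(\phi_\gamma). \tag{5}$$
Since $\langle e\cdot p,\phi_\gamma\rangle=\mathcal E(e\cdot p,\phi_\gamma)\le\mathcal E(\phi_\gamma)^{1/2}$, this quantity is at most $1$.

For $f\in\mathcal K$, (2) gives $\mathcal E(\phi_\gamma,f)=\langle e\cdot p,f\rangle$. Hence $D_e^0\le\mathcal E(\phi_\gamma)$. As in (a), any weak limit $\phi$ of $\phi_\gamma$ lies in $\mathcal K$ and satisfies $\mathcal E(\phi)=\langle e\cdot p,\phi\rangle$. Along the corresponding subsequence, $\gamma D_e^\gamma\to2\langle e\cdot p,\phi\rangle-\mathcal E(\phi)\le D^0_e$. ∎

## 3. Two facts about first integrals

**Lemma 3.1.** *A function $f\in\mathcal V$ lies in $\mathcal K_\Gamma$ if and only if $f\in\mathcal K$ and $\nabla_pf$ is parallel to $\nabla_pH$ almost everywhere.*

*Proof.* Let $f\in\mathcal K_\Gamma$. Away from the set $\{\nabla_pH=0\}$, $f$ is locally a function of $H$. There $Af=0$ and the gradients are parallel. To remove this set, multiply a test function by a cutoff $\chi_\epsilon$ that depends on $|\nabla_pH|/\epsilon$. On compact sets, $A\chi_\epsilon$ is $O(1/\epsilon)$ and is supported on a set of volume $O(\epsilon^d)$. Since $d\ge2$, it tends weakly to $0$ in $L^2_{\rm loc}$. Hence $f\in\mathcal K$.

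Conversely, suppose $f\in\mathcal K$ and the gradients are parallel. The level sets of $H(q,\cdot)$ are connected, because $H$ is convex in $p$ and $d\ge 2$. So $f=F(q,H)$, with $F$ defined on $O=\{(q,E):V_H(q)<E\}$.

Let $v(q,E)$ be the volume of $\{p:H(q,p)\le E\}$. This is a positive $C^1$ function on $O$, and
$$\int p_i\,\partial_{p_j}H\,\delta(H-E)\,dp=\delta_{ij}v,\qquad \int\partial_{q_i}H\,\delta(H-E)\,dp=-\partial_{q_i}v .$$
Testing $Af=0$ with $p_i\psi(q,H)$, where $\psi\in C_c^1(O)$, therefore gives $\int_OF\,\partial_{q_i}(v\psi)\,dq\,dE=0$. Thus $\nabla_qF=0$ on $O$, and $f\in\mathcal K_\Gamma$. ∎

**Lemma 3.2.** *If $H\in\mathcal T$, then $\mathcal K\subset W^{1,2}_{\rm loc}(M)$.*

*Proof.* The Hamiltonian flow $\Phi_t$ is $C^1$. Testing with $\varphi\circ\Phi_t$ shows that $f\circ\Phi_t=f$ for $f\in\mathcal K$. Write $(q',p')=\Phi_t(q,p)$. Near any given point, $\partial q'/\partial p=t\nabla_p^2H+o(t)$ is invertible for small $t>0$. So $(q,q')$ are local $C^1$ coordinates.

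The derivative of $f$ in $q'$ at fixed $q$ lies in $L^2_{\rm loc}$, because $\nabla_pf$ does. The derivative in $q$ at fixed $q'$ lies in $L^2_{\rm loc}$ for the same reason, because $f(q,p)=f(q',p')$. ∎

## 4. Generic Hamiltonians: proof of Theorem 2(a)

We combine semicontinuity with perturbations along tall towers. This general strategy is due to Mañé and Bochi [Bo], who used it for Lyapunov exponents. Here, a $C^2$-small perturbation at the base of a tower removes a fixed amount of a first integral, however tall the tower is. Many disjoint towers then give a contradiction.

### Step 1. Semicontinuity

Let $\|\cdot\|_1$ be the norm of $W^{1,2}(M,dq\,dp)$. Let $\Pi_H$ be the orthogonal projection of this space onto
$$\mathcal J(H)=\{f\in W^{1,2}:\{H,f\}=0\}.$$
Suppose $H_n\to H$ in $C^1$. Every weak limit point of $\Pi_{H_n}g$ lies in $\mathcal J(H)$, and so is orthogonal to $g-\Pi_Hg$. Expanding the square gives
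$$\|\Pi_{H_n}g\|_1^2=\|\Pi_Hg\|_1^2-\|\Pi_{H_n}g-\Pi_Hg\|_1^2+o(1). \tag{6}$$

In particular, $H\mapsto\|\Pi_Hg\|_1$ is upper semicontinuous on $\mathcal T$. On a residual set, it is continuous for every $g$ in a countable dense subset of $W^{1,2}$, and hence for every $g$. Fix $H_*$ in this residual set.

**Claim.** *Every $g\in\mathcal J(H_*)$ satisfies $dg\wedge dH_*=0$ almost everywhere.*

The claim implies the theorem. Indeed, if $f\in\mathcal K(H_*)$ and $\chi\in C_c^\infty(\mathbb R)$, then $\chi(H_*)f\in\mathcal J(H_*)$ by Lemma 3.2. So $f\in\mathcal K_\Gamma$ by Lemma 3.1.

Suppose that the claim fails for some $g$. By the choice of $H_*$,
$$\|g-\Pi_Hg\|_1^2=\|g\|_1^2-\|\Pi_Hg\|_1^2\to0\qquad\text{as }H\to H_*\text{ in }\mathcal T. \tag{7}$$

### Step 2. A flow box

Choose $x_0$ with $dH_*(x_0)\neq0$ such that $dg\wedge dH_*\ne0$ on a set of positive measure in every neighbourhood of $x_0$. Choose a small closed $(2d-1)$-disc $\Sigma$ centred at $x_0$ and transverse to the flow, and a small $\tau\in(0,1)$. For all $H$ that are $C^2$-close to $H_*$, with flow $\Phi_t$, the following hold with uniform constants.

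- The map $(t,z)\mapsto\Phi_tz$ embeds $[-2\tau,2\tau]\times\Sigma$, with $C^1$ bounds on the map and its inverse. In particular, successive visits to $\Sigma$ are more than $4\tau$ apart.
- Volume in these coordinates is $j(z)\,dt\,dz$, with $j$ bounded above and below.
- All orbits through $\Sigma$ lie in a compact invariant set $Y$ of bounded volume.

For $u\in\mathcal J(H)$ we have $u\circ\Phi_t=u$. Since the flow is symplectic,
$$X_u\circ\Phi_t=D\Phi_t\,X_u\quad\text{a.e.} \tag{8}$$

The $2d-1$ coordinates of $z$ are first integrals in the box, and their differentials span the annihilator of $X_H$. So for $H=H_*$, one of them, $h$, satisfies $\{h,g\}\ne0$ on a set of positive measure near $x_0$. We use the same coordinate for nearby $H$. As a function on $M$ near $x_0$, it depends continuously on $H$ in the $C^1$ topology. By (8), $\{h,u\}$ depends only on $z$ when $u\in\mathcal J(H)$.

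By (7), there are $c,\delta>0$ such that the $C^2$-ball $\mathcal N$ of radius $3\delta$ about $H_*$ lies in $\mathcal T$, and every $H\in\mathcal N$ has the properties above and satisfies
$$\big|\{z\in\Sigma:\ |\{h,\Pi_Hg\}(z)|\ge c\}\big|\ge4c. \tag{9}$$
From now on $T\ge2$ is a parameter. The constants $C,\Lambda,\epsilon,c_1,c_2$ below are independent of $T$ and of $H\in\mathcal N$.

### Step 3. Good points

Call $z\in\Sigma$ *good* for $H$ if $|\{h,\Pi_Hg\}(z)|\ge c$ and
$$|dh(v)|^2\le\frac\Lambda T\int_{-T}^T|D\Phi_t(z)v|^2\,dt\qquad\text{for all }v\in T_zM. \tag{10}$$

**Lemma 4.1.** *For a suitable $\Lambda$, the good points have measure at least $3c$.*

*Proof.* Put
$$\Theta(x)=\sup_{v\neq0}\frac{T|v|^2}{\int_{-T/2}^{T/2}|D\Phi_t(x)v|^2\,dt},\qquad I=[-T/4,T/4].$$
Let $v_1,\dots,v_{2d}$ be an $L^2(I)$-orthonormal basis of the solutions of the linearized equation along the orbit of $x$. For $s\in I$ we have $I\subset[s-T/2,s+T/2]$, so $\Theta(\Phi_sx)\le T\sum_i|v_i(s)|^2$. Integrating over $s\in I$ and $x\in Y$ gives $\int_Y\Theta\le4d|Y|$.

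Consequently $\int_\Sigma\inf_{0\le s\le\tau}\Theta(\Phi_sz)\,dz\le C$. For $0\le s\le\tau$ we also have $|dh(v)|=|dh(D\Phi_sv)|\le C|D\Phi_sv|$. By Markov's inequality, (10) fails on a set of measure at most $c$ when $\Lambda$ is large. Now use (9). ∎

### Step 4. One perturbation

Call $B\subset\Sigma$ *wandering* if $\Phi_t(B)\cap B=\emptyset$ for $0<t\le4T$. Then $(t,z)\mapsto\Phi_tz$ is injective on $[-2T,2T]\times B$, so $|B|\le C/T$.

**Lemma 4.2.** *There is $c_1>0$ with the following property. Let $H$ be smooth, with $\|H-H_*\|_{C^2}<2\delta$. Let $B\subset\operatorname{int}\Sigma$ be open and wandering. Let $G\subset B$ be a compact set of good points with $|G|\ge c\tau/(6T)$. Then there are smooth $W_n$, supported in $\Phi_{[0,\tau]}(B)$, such that*
$$\|W_n\|_{C^2}\le\delta,\qquad\|W_n\|_{C^1}\to0,\qquad\liminf_n\|\Pi_{H+W_n}g-\Pi_Hg\|_1\ge c_1 .$$

*Proof.* In this proof, $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with everything else fixed. Extend $h$ as a first integral to the tube $\Phi_{(-2T,2T)}(B)$.

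Fix $a\in C_c^\infty(0,\tau)$ with $\int a=1$, depending only on $\tau$. Take $\psi\in C_c^\infty(B)$ with $0\le\psi\le1$ and $\psi=1$ on $G$. Take smooth $1$-periodic functions $w_n$ with $|w_n|,|w_n'|,|w_n''|\le1$ and $w_n'''=O(n^{1/2})$, such that $|w_n''|=1$ outside a fraction $O(n^{-1/2})$ of each period. Set
$$W_n=\epsilon n^{-2}a(t)\psi(z)\,w_n(nh).$$
Then $\|W_n\|_{C^1}=O(1/n)$ and
$$\nabla^2W_n=\epsilon a\psi\,w_n''(nh)\,dh\otimes dh+O(1/n).$$
The bound on $dh$ in the short box is uniform. So a uniform choice of $\epsilon>0$ gives $\|W_n\|_{C^2}\le\delta$ for large $n$.

*The perturbed flow.* Let $\Phi^n$ be the flow of $H+W_n$. Put $D=\Phi_{[-T,0]}(G)$ and $T'=T+\tau$. The hypothesis on $G$ gives $|D|\ge c_2>0$.

For $x\in D$ and $0\le t\le T'$ we have $\Phi^n_tx=\Phi_tx+O(1/n)$. Moreover,
$$\{H+W_n,h\}=\epsilon n^{-2}w_n(nh)\{a\psi,h\}=O(n^{-2}).$$
So along the perturbed orbit, $w_n''(nh)$ equals $s_n(x):=w_n''(nh(x))$ up to $O(n^{-1/2})$.

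Write $D\Phi_t^n(x)=D\Phi_t(x)Z_t$, and let $Nv=dh_x(v)X_h(x)$. Both $dh$ and $X_h$ are invariant under $\Phi$, so
$$\dot Z=\big(\epsilon\, a\,s_nN+o(1)\big)Z,$$
where $a$ is evaluated along the unperturbed orbit. That orbit crosses the support of $a$ exactly once, and $N^2=0$. Hence, uniformly on $D$,
$$D\Phi^n_{T'}=D\Phi_{T'}\,(I+\epsilon s_nN)+o(1). \tag{11}$$

*A Poisson bracket that jumps.* Put $f=\Pi_Hg$ and $f_n=\Pi_{H+W_n}g$. Pass to a subsequence along which $\|f_n-f\|_1$ tends to its lower limit $\rho$ and $f_n\rightharpoonup f'$. Then $f'\in\mathcal J(H)$ and $\|f'-f\|_1\le\rho$.

Let $b_n=\{f,f_n\}=\{f,f_n-f\}$, so that $\|b_n\|_{L^1}\le\|g\|_1\|f_n-f\|_1$. The maps $\Phi^n_{T'}$ preserve volume and converge uniformly, so $X_f\circ\Phi^n_{T'}\to X_f\circ\Phi_{T'}$ in $L^2(D)$. Apply (8) to $f$ and $\Phi$, and to $f_n$ and $\Phi^n$. Using (11) and the symplecticity of $D\Phi_{T'}$, we get
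$$b_n\circ\Phi_{T'}^n-b_n=\epsilon s_n\{h,f\}\{h,f_n\}+o(1)\qquad\text{in }L^1(D).$$

On $D$ we have $|\{h,f\}|\ge c$. Also $|s_n|=1$ outside a set of vanishing measure, and $\{h,f_n\}\rightharpoonup\{h,f'\}$ in $L^2(D)$. Therefore
$$2\|g\|_1\,\rho\ge\epsilon c\int_D|\{h,f'\}| .$$
Apply (10) with $v=X_u(z)$, where $u=f'-f$. This gives
$$\int_D\{h,u\}^2=T\int_G\{h,u\}^2j\,dz\le\Lambda\int_G\int_{-T}^T|\nabla u(\Phi_tz)|^2\,dt\,j\,dz\le\Lambda\rho^2 .$$
Combining the last two estimates,
$$2\|g\|_1\,\rho\ge\epsilon c\,|D|^{1/2}\big(c|D|^{1/2}-\Lambda^{1/2}\rho\big).$$
Since $|D|\ge c_2$, this bounds $\rho$ below by a uniform constant $c_1>0$. ∎

### Step 5. Many disjoint perturbations

Fix an integer $J>2\|g\|_1^2/c_1^2$. Then fix $T$ so large that any $J$ wandering sets have total measure at most $c$.

By Robinson's theorem [Ro], the closed orbits of a generic smooth Hamiltonian lie in countably many one-parameter families. Since $d\ge2$, they form a null set. So we can choose a smooth $H^0$ with $\|H^0-H_*\|_{C^2}<\delta$ for which almost every $z\in\Sigma$ is non-periodic.

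Join two non-periodic points of $\Sigma$ if one flows to the other in time at most $4T$. Each point has at most $2T/\tau$ neighbours. Each also has a wandering neighbourhood, so the non-periodic points split into countably many wandering Borel sets. Treat these sets in turn, giving each point the first colour not yet used by its neighbours. This partitions the non-periodic points into $m\le3T/\tau$ wandering Borel sets.

Choose compact subsets $C_1,\dots,C_m\subset\operatorname{int}\Sigma$ of these sets that cover $\Sigma$ up to measure $c$. Choose open sets $B_i\supset C_i$ whose closures are disjoint, wandering and contained in $\operatorname{int}\Sigma$. By compactness, there are $\beta>0$ and disjoint open sets $O_i\subset M$ with the following property. If $H\in\mathcal N$ and $\|H-H^0\|_{C^1}<\beta$, then each $B_i$ is wandering for $H$ and $\Phi_{[0,\tau]}(B_i)\subset O_i$.

We construct $H^1,\dots,H^J$, using a new index $i$ at each step. The good points of $H^{l-1}$ have measure at least $3c$. At most $c$ of this lies outside $\bigcup C_i$, and at most $c$ lies in the sets already used. So some unused $C_i$ contains a compact set of good points of measure at least $c/(2m)\ge c\tau/(6T)$.

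By Lemma 4.2 and (6), there is a smooth $H^l=H^{l-1}+W$, with $W$ supported in $O_i$, such that $\|W\|_{C^2}\le\delta$, $\|W\|_{C^1}<\beta/J$, and
$$\|\Pi_{H^l}g\|_1^2\le\|\Pi_{H^{l-1}}g\|_1^2-c_1^2/2 .$$
The supports are disjoint, so $\|H^l-H^0\|_{C^2}\le\delta$ and the construction can continue. After $J$ steps, $\|\Pi_{H^J}g\|_1^2<0$. This contradiction proves the claim. ∎

## 5. Generic potentials: proof of Theorem 2(b)

A potential cannot be localized in phase space, so we need a different perturbation. We use short plane waves, which act on an orbit where it is tangent to the wave fronts. This is the mechanism known as scattering on resonances [Ne].

### Step 1. Reduction

Give $\mathcal V$ the norm defined by $H_0$. For $\psi\in C_c^\infty(M)$ and $i<j$, put
$$\ell(f)=\int\psi\,(p_i\partial_{p_j}f-p_j\partial_{p_i}f)\,dq\,dp,\qquad N_\ell(H)=\sup\{|\ell(f)|:f\in\mathcal K(H),\ \|f\|_{\mathcal V}\le1\}.$$
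If $H_n\to H$ in $C^1$, weak limits of elements of $\mathcal K(H_n)$ lie in $\mathcal K(H)$. So $\{N_\ell<\epsilon\}$ is open. By Lemma 3.1, $\mathcal K=\mathcal K_\Gamma$ once $N_\ell$ vanishes for a suitable countable family of $\ell$. It therefore suffices to show that each set $\{N_\ell<\epsilon\}$ is dense.

Fix $\ell$, $\epsilon$ and a smooth $H=|p|^2/2+V\in\mathcal P_\alpha$ with $\nabla V\ne0$ a.e. Such $H$ are dense. We will approximate $H$ by elements of $\{N_\ell<\epsilon\}$.

### Step 2. Traces on resonant hypersurfaces

Let $f\in\mathcal K(H)$ and $\eta=\nabla_pf$. Differentiating $Af=0$ gives $A\eta=-\nabla_qf$ and $A\nabla_qf=\nabla^2V\eta$ in distributions. So along almost every orbit, $\eta$ is a classical solution of the Jacobi equation
$$\ddot\eta=-\nabla^2V(q_t)\,\eta . \tag{12}$$

For $k\in\mathbb Z^d\setminus\{0\}$, the hypersurface $\Sigma_k=\{k\cdot p=0,\ k\cdot\nabla V\ne0\}$ is transverse to the flow. A *patch* is a closed ball $U\subset\Sigma_k$. The solution space of (12) is finite-dimensional. So for small $\tau$ there is a continuous matrix kernel $w$ such that every solution along the orbit of $z\in U$ satisfies
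$$\eta(0)=\int_0^\tau w(t,z)\,\eta(t)\,dt . \tag{13}$$
Thus the trace $f\mapsto\eta|_U$ is a bounded linear map $\mathcal K(H)\to L^2(U)$.

*If $k\cdot\eta=0$ a.e. on $\Sigma_k$ for every $k$, then $\ell(f)=0$.* To see this, note that for almost every $x=(q,p)$ three things hold: $p$ and $\nabla V(q)$ are linearly independent; $\eta$ is continuous along the orbit of $x$; and $k\cdot\eta=0$ whenever this orbit crosses $\Sigma_k$.

Take a unit vector $v\perp p$ with $v\cdot\nabla V(q)\ne0$, and integer vectors with $k_j/|k_j|\to v$. The function $t\mapsto v\cdot p_t$ has a simple zero at $0$. So the orbit crosses $\Sigma_{k_j}$ at times $t_j\to0$, and $v\cdot\eta(x)=0$. Such vectors $v$ span $p^\perp$. Hence $\eta(x)$ is parallel to $p$, and $\ell(f)=0$.

The set
$$\mathcal Z=\{f\in\mathcal K(H):\|f\|_{\mathcal V}\le1,\ |\ell(f)|\ge\epsilon\}$$
is weakly compact. So there is a finite set $\mathcal F$ of pairwise non-parallel vectors such that each $f\in\mathcal Z$ has $k\cdot\eta\not\equiv0$ on $\Sigma_k$ for some $k\in\mathcal F$.

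For $k\in\mathcal F$, consider the patches in $\Sigma_k$ that avoid the hyperplanes $\{k'\cdot p=0\}$ for all other $k'\in\mathcal F$. Their interiors cover $\Sigma_k$ up to a null set. By compactness again, there are finitely many such patches, and a number $\theta>0$, such that
$$\text{each }f\in\mathcal Z\text{ satisfies }\|k\cdot\eta\|_{L^1(U)}>\theta\text{ on one of these patches }U\subset\Sigma_k. \tag{14}$$

### Step 3. The perturbation

Let $\zeta\in C_c^\infty(Q)$ equal $1$ near the projections of these patches. For $\sigma\ge1$, put
$$W_n=\sigma n^{-3/2}\zeta(q)\sum_{k\in\mathcal F}\cos(nk\cdot q).$$
For fixed $\sigma$ we have $\|W_n\|_{C^{1,\alpha}}=O(n^{\alpha-1/2})\to0$.

**Lemma 5.1.** *Let $f_n\in\mathcal K(H+W_n)$ satisfy $\|f_n\|_{\mathcal V}\le1$, and suppose $f_n\rightharpoonup f$ along a subsequence. Then on each chosen patch,*
$$\|k\cdot\nabla_pf\|_{L^1(U)}\le C\sigma^{-1/2},$$
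*with $C$ independent of $\sigma$ and of the sequence.*

This lemma finishes the proof. Choose $\sigma$ with $C\sigma^{-1/2}<\theta$. If $N_\ell(H+W_n)\ge\epsilon$ for infinitely many $n$, a weak limit of maximizers would lie in $\mathcal Z$ and contradict (14). So $N_\ell(H+W_n)<\epsilon$ for large $n$. Finally, graph functions are even in $p$, so Theorem 1(c) gives $D^0_e=0$ on the torus.

*Proof of Lemma 5.1.* Choose $\tau$ so small that the following hold near the unperturbed orbits from $U$, for $|t|\le\tau$: $\zeta=1$, and the quantities $k\cdot\nabla V$ and $k'\cdot p$, for $k'\in\mathcal F\setminus\{k\}$, stay away from $0$. The perturbed flows $\Phi^n$ converge uniformly to $\Phi$, so the same holds for them when $n$ is large. Below, $o(1)$ refers to $n\to\infty$ at fixed $\sigma$, uniformly in $z\in U$.

*The integrated Hessian.* Along the perturbed orbit $(q^n_t,p^n_t)$ of $z=(q,p)\in U$, put
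$$I_n(t)=\int_{-\tau}^t\nabla^2W_n(q^n_s)\,ds=-\sigma n^{1/2}\sum_{k'\in\mathcal F}k'\otimes k'\int_{-\tau}^t\cos(nk'\cdot q_s^n)\,ds .$$
All the phases $k'\cdot q^n_s$ have bounded second derivatives. For $k'\ne k$, one integration by parts shows that the integral is $O(1/n)$.

For $k'=k$, the phase has its only critical point at $s=0$, and its second derivative is $-k\cdot\nabla V(q_s^n)+o(1)$. By integration by parts, any interval in $\{|s|\ge Ln^{-1/2}\}$ contributes $O(L^{-1}n^{-1/2})$. For fixed $L$ and $|s|\le Ln^{-1/2}$,
$$nk\cdot q_s^n=nk\cdot q-n\nu s^2/2+o(1),\qquad\nu=k\cdot\nabla V(q).$$
So $I_n$ is uniformly bounded at fixed $\sigma$. By Fresnel's integral, $I_n-\tilde I_n=o(1)$ in $L^1(-\tau,\tau)$, where
$$\tilde I_n(t)=-\beta_n\,k\otimes k\,\mathbf 1_{t>0},\qquad\beta_n(z)=\sigma\sqrt{2\pi/|\nu|}\,\cos\big(nk\cdot q-\tfrac\pi4\operatorname{sgn}\nu\big).$$

*The Jacobi fields.* For a.e. $z$, the function $\eta_n(t)=(\nabla_pf_n)(\Phi_t^nz)$ solves (12) for the potential $V+W_n$. With $\xi_n=\dot\eta_n+I_n\eta_n$, this reads
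$$\dot\eta_n=\xi_n-I_n\eta_n,\qquad\dot\xi_n=-\nabla^2V(q^n_t)\eta_n+I_n\xi_n-I_n^2\eta_n .$$
Replace $I_n$ by $\tilde I_n$ and $q_t^n$ by the unperturbed orbit, keeping the data at $t=-\tau$. Call the first component of the resulting solution $\tilde\eta_n$. It is continuous, it solves the unperturbed equation (12) on each side of $0$, and its derivative jumps at $0$ by $\beta_n(k\cdot\tilde\eta_n(0))\,k$.

The data at $-\tau$ are bounded by $C\|\tilde\eta_n\|_{L^2(-\tau,0)}$. Gronwall's inequality therefore gives
$$\sup_t|\eta_n-\tilde\eta_n|\le o(1)\,\|\eta_n\|_{L^2(-\tau,\tau)}.$$
On each side of $0$, equation (12) bounds $\tilde\eta_n$ and its derivative by $C\|\tilde\eta_n\|_{L^2(-\tau,\tau)}$, with $C$ independent of $\sigma$. The jump condition then gives
$$(1+|\beta_n|)\,|k\cdot\tilde\eta_n(0)|\le C\|\tilde\eta_n\|_{L^2(-\tau,\tau)}.$$
Applying (13) to $\tilde\eta_n$, we obtain
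$$\Big|k\cdot\int_0^\tau w(t,z)\eta_n(t)\,dt\Big|\le\Big(\frac C{1+|\beta_n(z)|}+o(1)\Big)\|\eta_n\|_{L^2(-\tau,\tau)} . \tag{15}$$

*Passage to the limit.* The maps $(t,z)\mapsto\Phi^n_tz$ are injective on $[-\tau,\tau]\times U$, since $k\cdot p^n_t$ is strictly monotone. They converge uniformly. Their Jacobians $|k\cdot\nabla(V+W_n)(q)|/|k|$ converge uniformly to a positive limit.

It follows that $\eta_n\rightharpoonup(\nabla_pf)\circ\Phi$ in $L^2([-\tau,\tau]\times U)$, and that the upper limit of the norms is bounded independently of $\sigma$. By (13), the expression inside the absolute value in (15) converges weakly in $L^2(U)$ to the trace of $k\cdot\nabla_pf$.

The phase $nk\cdot q$ equidistributes on $U$, so
$$\limsup_n\int_U(1+|\beta_n|)^{-2}\,dz\le C/\sigma.$$
Integrate (15) over $U$ and apply the Cauchy–Schwarz inequality. ∎

## 6. Smooth potentials: proof of Theorem 3

We use Pöschel's smooth KAM theorem [Pö] in the following form. Let $\Omega=\{|\omega-e|<1/2\}$. For $\kappa>0$, let
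$$\Omega_\kappa=\{\omega:\ |\omega-e|\le1/4,\ \ |k\cdot\omega|\ge\kappa|k|^{-d}\ \text{ for all }k\in\mathbb Z^d\setminus\{0\}\}.$$

> Fix $V\in C^\infty(\mathbb T^d)$ and $\kappa>0$. For all small $\varepsilon$ there is a $C^\infty$ diffeomorphism $\Psi$ from $\mathbb T^d\times\Omega$ onto an open subset of $M$, tending to the identity in $C^1$ as $\varepsilon\to0$. On $\mathbb T^d\times\Omega_\kappa$, it conjugates the linear flow $(\theta+t\omega,\omega)$ to the flow of $|p|^2/2+\varepsilon V$.

Fix a small $\kappa$ and then a small $\varepsilon$, and multiply momenta by $P=\varepsilon^{-1/2}$. This gives smooth coordinates $(\theta,\omega)$ on a bounded open set $\mathcal O\subset M$. For the original Hamiltonian $H$, we have on $\mathcal O$
$$e\cdot p\ge P/4,\qquad\big|H/P^2-|\omega|^2/2\big|\le\tfrac1{100},\qquad A\omega=0\ \text{ wherever }\omega\in\Omega_\kappa. \tag{16}$$
Each torus $\{\omega=\text{const}\}$ is a graph over $q$.

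### Part (a)

The upper bound is in Theorem 1(c). For small $\kappa$, the set $\Omega_\kappa$ has positive measure. Let $\omega_0$ be one of its density points.

A smooth function that vanishes on $\Omega_\kappa$ vanishes to infinite order at $\omega_0$. Otherwise its first nonzero Taylor term would keep it nonzero on a small open cone with vertex $\omega_0$. Thus $|A\omega|\le C_N|\omega-\omega_0|^N$ near $\omega_0$, for every $N$, uniformly in $\theta$.

Let $\psi\ge0$ be a nonzero test function, and put $f_r=\psi((\omega-\omega_0)/r)$. For small $r$ and every $N$,
$$\langle e\cdot p,f_r\rangle\ge cr^d,\qquad\mathcal E(f_r)\le Cr^{d-2},\qquad\|Af_r\|\le C_Nr^N .$$
Apply (2) with $u=\phi_\gamma$ and $\varphi=f_r$. By (5) and the bound $\|\phi_\gamma\|\le C$,
$$cr^d\le C(\gamma D_e^\gamma)^{1/2}r^{(d-2)/2}+C_N\gamma^{-1}r^N .$$
Take $r=\gamma^s$ with $s=\epsilon/(d+3)$, and $N>d+1/s$. For small $\gamma$ the last term is negligible, so $\gamma D^\gamma_e\ge c'\gamma^{s(d+2)}\ge\gamma^\epsilon$. ∎

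### Part (b)

For $d=2$, KAM tori separate the energy levels. We use this to build an exact Lipschitz first integral that, on each energy level, is constant across every gap between the tori.

Write $\omega=se_a$, where $e_a$ is the unit vector at angle $a$ from $e$. For small $\kappa$, the compact set
$$\mathcal C=\{a:\ |a|\le\tfrac1{10},\ \ |k\cdot e_a|\ge2\kappa|k|^{-2}\ \text{ for all }k\ne0\}$$
has positive measure. If $a\in\mathcal C$ and $|s-1|\le1/10$, then $\omega\in\Omega_\kappa$. Put
$$m(a)=|\mathcal C\cap(-\infty,a]|,\qquad G(a)=m(a)\big(|\mathcal C|-m(a)\big).$$
The function $G$ is Lipschitz, nonnegative and not identically zero. It is supported in $|a|\le1/10$, and $G'=0$ off $\mathcal C$.

Choose a smooth $\chi\ge0$ that equals $1$ on the window $\mathcal W=\{E:|E/P^2-1/2|\le1/50\}$ and vanishes for $|E/P^2-1/2|\ge1/20$. Define
$$f=\chi(H)\,G(a)\ \text{ on }\mathcal O,\qquad f=0\ \text{ elsewhere}.$$
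By (16), $f$ is supported in the compact set $\{|s-1|\le1/10,\ |a|\le1/10\}\subset\mathcal O$. It is Lipschitz and not identically zero.

Almost everywhere, $Af=\chi(H)G'(a)\,Aa$. Off $\mathcal C$ we have $G'(a)=0$, and on $\mathcal C$ we have $\chi(H)Aa=0$. So $f\in\mathcal K$. Since $f\ge0$ and $e\cdot p>0$ on its support, Theorem 1(c) gives
$$D_e^0\ge\frac{\langle e\cdot p,f\rangle^2}{\mathcal E(f)}>0 .\qquad∎$$

### Part (c)

We may take $P$ so large that $\mathcal W\subset(\max V,\infty)$. Let
$$K=\{x\in\mathcal O:\ H\in\mathcal W,\ a\in\mathcal C\}.$$
This is a union of KAM tori, and it has positive measure.

*The set $K$ is $\mathcal G$-measurable up to a null set.* On $\{H\in\mathcal W\}\setminus K$, the function $f$ from (b) takes only countably many values. On $K$ its distribution has no atoms, because $m$ maps Lebesgue measure on $\mathcal C$ to Lebesgue measure on $[0,|\mathcal C|]$. So $K$ is determined by $H$ and $f$ up to a null set.

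Let $\bar V$ be the Lebesgue average of $V$. We next show that
$$\int_K(V-\bar V)\,d\mu>0. \tag{17}$$

Consider a torus in $K$, of energy $E$. The restriction of the symplectic form to it is exact and invariant under a minimal linear flow, so it vanishes. The torus is therefore a graph $p=b+\nabla w(q)$ with $b\in\mathbb R^2$ constant. Averaging $|b+\nabla w|^2=2(E-V)$ over $q$ gives
$$|b|^2<2(E-\bar V).$$
The inequality is strict because $V$, and hence $w$, is not constant.

Write $[\cdot]$ for the time average on the torus. Since $[\nabla w\cdot p]=0$, we have
$$[|p|^2]=b\cdot[p]\le|b|\,[|p|^2]^{1/2}.$$
Thus $2(E-[V])=[|p|^2]\le|b|^2<2(E-\bar V)$. So $[V]>\bar V$ on every torus in $K$, and (17) follows from the invariance of $\mu$.

Now choose $u\in C_c^\infty(\max V,\infty)$ with $u(E)=-E$ near $\mathcal W$. Regard $u$ and its derivatives as functions of $H$. Then $Su=(u''-u')|p|^2+2u'$. Put
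$$g=u-2u'-2(u''-u')(H-\bar V),$$
which is a bounded continuous function of $H$. For every $\varphi\in\mathcal V$,
$$\langle u,\varphi\rangle+\mathcal E(u,\varphi)-\langle g,\varphi\rangle=2\big\langle(u''-u')(V-\bar V),\varphi\big\rangle . \tag{18}$$

For $d=2$ and $E>\max V$, the position $q$ is uniformly distributed under the microcanonical measure on $\{H=E\}$. So (18) vanishes for all $\varphi\in\mathcal K_\Gamma$. This says that $u=R_1^\Gamma g$, where $R^\Gamma_\lambda$ is the resolvent of the graph diffusion.

On the other hand, $u''-u'=1$ on $K$, and $\mathbf 1_K$ lies in the $L^2$-closure of $\mathcal K$. By (17), the right side of (18) is nonzero for some $\varphi\in\mathcal K$. Hence $R_1g\ne R_1^\Gamma g$.

Since $R_1^\Gamma g$ is the orthogonal projection of $R_1g$ onto $\mathcal K_\Gamma$ for the product $\langle\cdot,\cdot\rangle+\mathcal E$, it has strictly smaller norm for that product. Therefore
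$$\lim_{\gamma\to0}\int_0^\infty e^{-t}\,\mathbb E\big[g(X^\gamma_0)g(X_t^\gamma)\big]\,dt=\langle g,R_1g\rangle>\langle g,R^\Gamma_1g\rangle .$$
As $g$ depends only on the energy, the two-time distributions differ. ∎

## 7. What remains open

For $d=2$, Theorems 2(b) and 3 show that the generic answer changes between $C^{1,\alpha}$ potentials with $\alpha<1/2$ and $C^\infty$ potentials. We do not locate the threshold. In particular, Theorem 2(a) perturbs the whole Hamiltonian and does not cover $C^2$-generic potentials.

For $d\ge3$, KAM tori do not separate energy levels. We do not decide whether $\mathcal K=\mathcal K_\Gamma$ for $C^\infty$-generic systems, or whether $D^0_e$ can vanish for a smooth potential.
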